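\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{R}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SSS}{\mathfrak{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\def\d{\mathrm{d}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title{Almost finite length and a Lojasiewicz inequality at arbitrary Type I singularities of Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

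\begin{document}
\maketitle

\begin{abstract}
We study Type I singularities of closed Ricci flows in all dimensions, with no assumption on the tangent flows. We prove that the modified Ricci flow has length at most $C(\log S)^C$ over any time interval of length $S$. Perelman's monotonicity gives the bound $CS^{1/2}$, and a bound independent of $S$ would give strong uniqueness. We also prove a Lojasiewicz inequality for the pointed $\WW$-entropy, in maximal form, with every exponent below $1/2$. The constants depend only on the dimension, the Type I constant and a lower entropy bound. Along the way, we show that the noncollapsed Ricci shrinkers with a given curvature bound form a space of finite Minkowski dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

At a Type I singularity of a Ricci flow, every tangent flow is a smooth Ricci shrinker with bounded curvature \cite{Nab,EMT,MM}. Whether this shrinker depends on the sequence of scales is an old open problem; see the introduction of \cite{MM}. The usual approach is to bound the length of the rescaled flow by means of a Lojasiewicz inequality.

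Such inequalities have been found one class of models at a time. Compact shrinkers are treated in \cite{SW,CMZ}. For cylinders, the rigidity theorems of Colding--Minicozzi \cite{CM} and Li--Zhang \cite{LZ} were followed by the strong uniqueness theorems of Fang--Li \cite{FL1,FL2}; see also \cite{BL}. The paper \cite{FL2} covers $\R^k\times N$ when the Einstein factor $N$ satisfies an obstruction condition and a spectral condition, and Li \cite{Li} has removed both conditions. Li--Yan--Zhang \cite{LYZ} have settled the asymptotically conical case.

The noncompact results all rely on a description of the model at infinity. A general shrinker with bounded curvature has no such description, and its Jacobi fields may be unbounded, so Simon's method \cite{Sim} does not apply. To our knowledge, the only estimate available at a general Type I singularity is the one given by monotonicity. In this paper we improve that estimate, for all models at once, to within a logarithmic factor of what uniqueness requires.

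Let $\{M^n,(g(t))_{t\in[-T,0)}\}$ be a closed Ricci flow with
\begin{align}\label{eq:typeI}
|\Rm|\le A/|t|
\end{align}
and with entropy bounded below by $-Y$. The latter means that Perelman's entropy of each time slice is at least $-Y$ at all scales $\tau\le 2T$. We rescale so that $T=10$. Let $z$ be a point of the time-zero slice $Z_0$ of the completion used in \cite{FL2}. All we need about $z$ is that its conjugate heat flow
\[
\d\nu_t=(4\pi|t|)^{-n/2}e^{-f_z}\,\d V_{g(t)}
\]
is a limit of conjugate heat kernels based at points $(p_i,t_i)$ with $t_i\nearrow0$. Write $\WW_z(\tau)$ for the pointed $\WW$-entropy and $\Theta_z=\lim_{\tau\to0}\WW_z(\tau)$.

The modified Ricci flow $(g^z(s),f^z(s))$ is the pullback of $(e^sg(-e^{-s}),f_z(-e^{-s}))$ by the flow of $-\na f_z$. It satisfies
\begin{align}\label{eq:MRF}
\partial_sg^z=2\Phi,\qquad \partial_sf^z=\Tr\Phi,\qquad \Phi=\frac{g^z}{2}-\Ric(g^z)-\na^2f^z .
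\end{align}
For $s\ge0$ and $k\in\mathbb N^+$, we measure its speed by
\[
E(s):=\WW_z(e^{-s}/2)-\WW_z(2e^{-s}),\qquad D_k(s):=\sup_{\{f^z(s)\le k\}}[\Phi(s)]_k ,
\]
where $[\,\cdot\,]_k=\sum_{i\le k}|\na^i(\cdot)|$ and $\sup\emptyset=0$. By Perelman's formula, $E(s)$ is the integral of $2\|\Phi\|_{L^2}^2$ over $[s-\log2,s+\log2]$. Below, $C$ depends only on $n,A,Y$, and a subscript indicates a further dependence.

\begin{thm}[Almost finite length]\label{thm:length}
For every $z\in Z_0$, every $S\ge3$ and every measurable $I\subset[0,\infty)$ with $|I|\le S$,
\[
\int_I\big(E(s)^{1/2}+D_k(s)\big)\,\d s\le C_k(\log S)^C .
\]
\end{thm}

Thus the length between scale $1$ and a small scale $r$ is at most a power of $\log\log(1/r)$, while monotonicity and the Cauchy--Schwarz inequality give $\sqrt{\log(1/r)}$. In particular, the geometry near $z$ changes very rarely, even in the fixed gauge of \eqref{eq:MRF}.

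\begin{cor}\label{cor:partition}
For $S\ge3$, the interval $[0,S]$ can be divided into at most $C_k(\log S)^C$ intervals $[s_i,s_{i+1}]$ such that, for $s\in[s_i,s_{i+1}]$,
\[
[g^z(s)-g^z(s_i)]_k+[f^z(s)-f^z(s_i)]_k\le 1/k\quad\text{on }\{f^z(s_i)\le k\}.
\]
\end{cor}

Both statements come from a count of the scales at which the flow is not almost self-similar. For the term $E^{1/2}$, monotonicity gives this count with $\delta^{-2}$ in place of $\delta^{-1}$.

\begin{thm}[Number of non-self-similar scales]\label{thm:count}
For every $z\in Z_0$ and $\delta\in(0,1/3]$,
\[
\big|\{s\ge0:\ E(s)^{1/2}+D_k(s)>\delta\}\big|\le C_k\,\delta^{-1}|\log\delta|^C .
\]
Moreover, $E(s)^{1/2}+D_k(s)\le s^{-1}(\log s)^C$ outside a set of times of density zero.
\end{thm}

For their cylinders, Fang--Li \cite{FL2} prove a Lojasiewicz inequality with exponents $\gamma<2/3$, and summability of the entropy drops with exponents $\zeta>1/3$. The following version holds at every Type I singularity.

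\begin{thm}[Lojasiewicz inequality]\label{thm:loja}
For every $z\in Z_0$, $\gamma\in(0,1/2)$ and $\tau\in(0,1]$,
\begin{align}\label{eq:loja}
|\WW_z(\tau)-\Theta_z|\le C_\gamma\sup_{\tau'\le\tau}\big(\WW_z(\tau'/2)-\WW_z(2\tau')\big)^\gamma .
\end{align}
Furthermore, $\sum_{j\ge0}\big(\WW_z(2^{-j-1})-\WW_z(2^{-j})\big)^\zeta\le C_\zeta$ for every $\zeta>1/2$.
\end{thm}

Our last result bounds the size of the space of models, and hence of the set of tangent flows at $z$.

\begin{thm}[Finite dimensionality]\label{thm:dim}
Consider the complete $n$-dimensional Ricci shrinkers with $|\Rm|\le A$ and entropy at least $-Y$, pointed at a minimum of the potential. For each $\eta\in(0,1/2)$, they can be divided into at most $\eta^{-C}$ classes of pointed Gromov--Hausdorff diameter at most $\eta$.
\end{thm}

We do not prove uniqueness of Type I tangent flows. That would follow from Theorem \ref{thm:length} without the logarithm. We also do not remove the supremum in \eqref{eq:loja}. The powers are the natural ones for a statement covering all models: for the flow $\dot a=-a^{q}$, the speed exceeds $\delta$ for a time comparable to $\delta^{-1+1/q}$, and $q$ is arbitrary.

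The proof does not analyze the kernel of the stability operator or any obstruction. If the entropy is needed only up to an error $\delta$, the Gaussian weight confines the problem to a ball of radius $L=|\log\delta|^2$. On this ball the Lyapunov--Schmidt reduction has constants polynomial in $L$, and it yields an analytic function of a bounded number of variables. We show that $L^C$ such reductions cover all $\delta$-almost shrinkers, and that in each of them the analytic function may be replaced by a polynomial of degree at most $L$. By Yomdin's quantitative Sard theorem \cite{Yom}, the entropies of all $\delta$-almost shrinkers then lie in a set of measure $\delta L^C$. A flow of speed $\delta$ gains entropy at rate $\delta^2$, so it crosses this set in time $\delta^{-1}L^C$.

Several ingredients come from earlier work. Near-critical values were used to bound gradient trajectories by D'Acunto--Kurdyka \cite{DK}. The covering follows the contraction--extension scheme of \cite{CIM,CM,LZ,FL1}, and our extension step uses Kotschwar's energy method \cite{Kot}. The auxiliary potential in Section \ref{sec:loja} is taken from \cite{HJ,FL1}. A compactly supported finite-rank correction of the linearized operator also appears in \cite{OAI}, where unbounded Jacobi fields on shrinking surfaces are treated by a different method.

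Section \ref{sec:pre} contains the preliminaries and the definition of almost shrinkers. The finite-dimensional reduction is carried out in Section \ref{sec:red}. Section \ref{sec:cover} proves the covering and the Sard-type estimate, together with Theorem \ref{thm:dim}. The remaining results are proved in Section \ref{sec:loja}.

\section{Preliminaries}\label{sec:pre}

\subsection*{Weighted manifolds}
For a metric $g$ and a function $f$, set $\Delta_f=\Delta-\na_{\na f}$, $\d V_f=(4\pi)^{-n/2}e^{-f}\d V_g$, and
\[
\Phi=\frac g2-\Ric-\na^2f,\qquad \HH=\scal+|\na f|^2-f,\qquad w=2\Delta f-|\na f|^2+\scal+f-n .
\]
Direct calculation and the Bianchi identity give
\begin{gather}
w=-2\Tr\Phi-\HH,\qquad \na\HH=2\big(\Div\Phi-\na\Tr\Phi-\Phi(\na f)\big),\label{eq:id1}\\
w(g,f+\psi)-w(g,f)=2\Delta_f\psi-|\na\psi|^2+\psi .\label{eq:id2}
\end{gather}
Under a variation $(\dot g,\dot f)$, the derivative of the form $(|\na f|^2+\scal+f-n+1)\,\d V_f$ is
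\begin{align}\label{eq:var}
\Big(\langle\Phi,\dot g\rangle+w\big(\tfrac12\Tr\dot g-\dot f\big)\Big)\d V_f
\end{align}
up to a divergence; see \cite{Per} or \cite[Section 3]{FL2}.

\subsection*{Type I Ricci flows}
In the setting of the introduction, write
\[
g_s=e^sg(-e^{-s}),\qquad f_s=f_z(-e^{-s}),\qquad W(s)=\WW_z(e^{-s}).
\]
Then $-Y\le W\le0$ and $W'(s)=2\int|\Phi(g_s,f_s)|^2\d V_{f_s}$.

\begin{lem}\label{lem:typeI}
There is a point $p\in M$ such that the following hold for $s\ge-1$, with $r=d_{g_s}(p,\cdot)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\mathrm{inj}(g_s)\ge C^{-1}$ and $[\Rm(g_s)]_l\le C_l$ for all $l$.
\item $C^{-1}r^2-C\le f_s\le Cr^2+C$.
\item $[e^{-f_s}]_l+|w(g_s,f_s)|e^{-f_s}\le C_le^{-r^2/C}$ for all $l$.
\end{enumerate}
In particular, $E\le C$ and $D_k\le C_k$.
\end{lem}
\begin{proof}
Item (i) follows from \eqref{eq:typeI}, no local collapsing and Shi's estimates. By \cite[Propositions 2.7 and 2.8]{MM}, the conjugate heat kernel based at $(p_i,t_i)$ has two-sided Gaussian bounds centered at $p_i$. The proofs there use only the Type I constant and the noncollapsing constant. Passing to a subsequence with $p_i\to p$ gives (ii).

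Interior parabolic estimates on $[s,s+1]$ now bound the derivatives of $v=e^{-f_s}$. Since $v>0$, Taylor's formula along geodesics gives $|\na v|^2(x)\le Cv(x)\sup_{B(x,1)}[v]_2$. Finally, $wv=-2\Delta v+|\na v|^2/v+(\scal+f_s-n)v$.
\end{proof}

Let $\mathsf P_{t_0,t}$ be the solution operator of $\square=\partial_t-\Delta$ from time $t_0$ to time $t$. Since $\square|\na v|^2=-2|\na^2v|^2$ when $\square v=0$, we have
\begin{align}\label{eq:grad}
|\na\mathsf P_{t_0,t}\phi|\le\mathsf P_{t_0,t}|\na\phi|,\qquad |\na\mathsf P_{t_0,t}\phi|^2\le\frac{\sup\phi^2}{2(t-t_0)} .
\end{align}
We also use Wang's Harnack inequality \cite{Wan}:
\begin{align}\label{eq:wang}
(\mathsf P_{t_0,t}\phi)^2(x)\le\mathsf P_{t_0,t}(\phi^2)(y)\,\exp\Big(\frac{d_{g(t)}^2(x,y)}{2(t-t_0)}\Big).
\end{align}
To see it, let $\gamma:[t_0,t]\to M$ be a minimizing $g(t)$-geodesic from $y$ to $x$, and put $v=\mathsf P_{t_0,t'}\phi$. By \eqref{eq:grad}, the $t'$-derivative of $\mathsf P_{t',t}(v^2)(\gamma(t'))$ is at most
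\[
\mathsf P_{t',t}\big(-2|\na v|^2+2|\dot\gamma||v||\na v|\big)\le\tfrac12|\dot\gamma|^2\,\mathsf P_{t',t}(v^2).
\]

\subsection*{Almost shrinkers}
Fix $B\ge1$. From here to the end of Section \ref{sec:cover}, constants depend only on $n$ and $B$, the number $\ep>0$ is small, and $\ell=|\log\ep|$.

\begin{defn}
The class $\SSS(\ep)$ of \textbf{$\ep$-almost shrinkers} consists of the complete pointed weighted manifolds $\bM=(M^n,g,f,p)$ with $\mathrm{inj}\ge B^{-1}$, $[\Rm]_{40}\le B$, $|f(p)|\le B$, and
\[
[\Phi]_{20}+[\HH]_2\le\ep\quad\text{on }B(p,\ell^3).
\]
We set $\VV(\bM)=\int_{B(p,\ell^3)}\d V_f$.
\end{defn}

For an exact shrinker with $\HH=0$, the total weighted volume is the exponential of its entropy. Choose $B_1=B_1(n,B)$ so that $f+B_1\ge|\na f|^2+1$ on $B(p,\ell^3)$, and define
\[
b=2\sqrt{f+B_1},\qquad \Omega_L=\{x\in B(p,\ell^3):b(x)\le L\}.
\]
Let $\varphi_\sigma$ be the flow of $\na f$.

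\begin{lem}\label{lem:b}
For $\bM\in\SSS(\ep)$, the following hold on $B(p,\ell^3)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $|b-d(p,\cdot)|\le C$, $|\na b|\le1$, and $[\na^2f]_{20}+[\na b]_{20}\le C$.
\item $b/2-C\le\langle\na f,\na b\rangle\le b/2$ and $\Delta_fb\le C-b/2$.
\item For $C\le L\le\ell^3/2$, the set $\Omega_L$ is compact and its boundary, possibly empty, is uniformly smooth. Moreover, $\varphi_{-1}(\Omega_{3L/2})\subset\Omega_{0.92L}$ and $\mathrm{Vol}(\Omega_L)\le L^C$.
\end{enumerate}
\end{lem}
\begin{proof}
The derivative bounds and (ii) follow from $\na b=2\na f/b$, $\na^2f=g/2-\Ric-\Phi$ and $|\na f|^2=f-\scal+\HH$. In particular, $b\le d(p,\cdot)+C$. For the opposite bound we argue as in \cite{CZ}. Along a minimizing unit speed geodesic $\gamma$ from $p$, the second variation formula gives $\int\Ric(\dot\gamma,\dot\gamma)\le C$. Hence $f(\gamma(r))\ge(1/4-\ep/2)r^2-Cr-C$, and $\ep r^2\le1$. This proves (i).

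By (ii), $|\na b|\ge1/2$ where $b$ is large, which gives the regularity of $\partial\Omega_L$. Also $b\circ\varphi_1\ge e^{1/2}(b-C)$, and $\frac32e^{-1/2}<0.91$. This gives the inclusion. The Jacobian of $\varphi_1$ is bounded, so $\mathrm{Vol}(\Omega_{3L/2})\le C\,\mathrm{Vol}(\Omega_L)$, and the volume bound follows by iteration.
\end{proof}

\subsection*{Near-critical values of polynomials}
The next lemma is a case of Yomdin's theorem \cite{Yom}. We recall a proof, because the polynomial dependence on the degree is essential here.

\begin{lem}\label{lem:yomdin}
Let $P$ be a real polynomial on $\R^d$ of degree at most $D$, where $D\ge2$. Let $\gamma>0$ and $0<\rho\le1$, and put $K=\{|a|\le\rho,\ |\na P(a)|\le\gamma\}$. Then $P(K)$ can be covered by $D^{C(d)}$ intervals of length $\gamma$.
\end{lem}
\begin{proof}
For $y\in P(K)$, let $a(y)$ be the lexicographically smallest point of the compact set $K\cap P^{-1}(y)$. The graph of each coordinate $a_j$ is defined by a first-order formula with boundedly many variables and polynomials, of degree at most $2D$. For a fixed number of variables, cylindrical algebraic decomposition has polynomial complexity in the degree \cite[Chapter 11]{BPR}. Hence $P(K)$ is a union of $D^{C(d)}$ points and intervals on which $a$ is continuous and piecewise smooth. Also, the graph of $a_j$ lies on a plane algebraic curve of degree at most $D^{C(d)}$.

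So $a_j$ takes almost every value at most $D^{C(d)}$ times, and the curve $a$ has length at most $D^{C(d)}$ on each interval. Since $P(a(y))=y$ and $|\na P|\le\gamma$ along the curve, each interval has length at most $D^{C(d)}\gamma$.
\end{proof}

\section{Finite-dimensional reduction near almost shrinkers}\label{sec:red}

In this section and the next, we first choose a few large exponents, then a large radius $L_0$, and finally require $\ep$ to be small. For $L_0\le L\le\ell^2$, both $\ep$ and $e^{-L/100}$ are then smaller than each negative power of $L$ that occurs. We fix $\alpha\in(0,1)$ and write $\|\cdot\|_{k,\alpha}$ for the H\"older norms on $\Omega_L$.

\subsection*{The linear estimate}

\begin{lem}\label{lem:linear}
Let $\bM\in\SSS(\ep)$. Let $\DD$ be $\Delta_f+\frac12$ on vector fields, or $\Delta_f+2\Rm$ on symmetric $2$-tensors. There is an operator
\[
\Pi v=\sum_{j=1}^{d_0}\pi_j(v)e_j,\qquad d_0\le C,\qquad |\pi_j(v)|\le\sup_{\Omega_C}|v|,\qquad [e_j]_{20}\le C,
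\]
with $\pi_j$ linear and $e_j$ supported in $\Omega_C$, which has the following property. For $L_0\le L\le\ell^2$ and $0\le k\le4$, the Dirichlet problem for $\DD-\Pi$ on $\Omega_L$ is uniquely solvable. If $v=0$ on $\partial\Omega_L$ and $\beta\in\{0,1\}$, then
\begin{align}\label{eq:linear}
\|e^{-\beta b}v\|_{k+2,\alpha}\le L^C\|e^{-\beta b}(\DD-\Pi)v\|_{k,\alpha}.
\end{align}
\end{lem}
\begin{proof}
Let $K$ bound the zeroth order term of $\DD$. Put $m=4(K+1)$ and $\omega=b^me^{\beta b}$. By Lemma \ref{lem:b},
\[
\omega^{-1}\Delta_f\omega\le\Big(\frac mb+\beta\Big)\Big(C-\frac b2+\frac mb+\beta\Big).
\]
This is bounded above, and it is at most $-(K+1)$ where $b\ge b_0$, for a constant $b_0$. Thus there is a constant $\Lambda$ such that
\begin{align}\label{eq:barrier}
(\Delta_f+K-\Lambda\theta)\,\omega\le-\omega
\end{align}
for every function $\theta\ge0$ that equals $1$ on $\Omega_{b_0}$.

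Let $\varsigma>0$ be small. Choose at most $C(\varsigma)$ functions $\theta_i\ge0$ with $[\theta_i]_{20}\le C(\varsigma)$, supported in balls $B(x_i,\varsigma)\subset\Omega_{b_0+1}$, whose sum $\theta$ is at most $1$ and equals $1$ on $\Omega_{b_0}$. Define
\[
\Pi v=\Lambda\sum_i\theta_i\,T_i\big(v(x_i)\big),
\]
where $T_i$ is radial parallel transport from $x_i$.

Suppose $(\DD-\Pi)v=F$ and $v=0$ on $\partial\Omega_L$. Kato's inequality gives
\[
(\Delta_f+K-\Lambda\theta)|v|\ge-|F|-|\Pi v-\Lambda\theta v|\ge-|F|-\Lambda\varsigma\sup_{\Omega_{b_0+1}}|\na v| .
\]
By \eqref{eq:barrier} and the maximum principle,
\[
\sup\frac{|v|}{\omega}\le\sup\frac{|F|}{\omega}+\Lambda\varsigma\sup_{\Omega_{b_0+1}}|\na v| .
\]
Since $|\Pi v|\le\Lambda\sup_{\Omega_{b_0+1}}|v|$, interior estimates bound the last supremum by $C\sup_{\Omega_{b_0+2}}(|v|+|F|)$, with $C$ independent of $\varsigma$. Fixing $\varsigma$ small, we obtain $\sup|v|/\omega\le2\sup|F|/\omega$.

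The coefficients of $\DD$ and their derivatives are bounded by $CL$. Schauder estimates on balls of radius $L^{-1}$ therefore give \eqref{eq:linear}. The Dirichlet problem is injective and has index zero, so it is solvable.
\end{proof}

\subsection*{The analytic family}
Objects belonging to a reference almost shrinker $\bar\bM$ carry a bar, and norms are taken with respect to $\bar g$. The exponent $N_0$ in the next definition is fixed in the proof of Proposition \ref{prop:red}.

\begin{defn}\label{def:close}
Let $\bM,\bar\bM\in\SSS(\ep)$. We say that $\bM$ is \textbf{$L$-close} to $\bar\bM$ if there is an embedding $\psi:\bar\Omega_L\to B(p,\ell^3)$ with
\[
[\psi^*g-\bar g]_{10}+[\psi^*f-\bar f]_{10}\le L^{-N_0}.
\]
\end{defn}

\begin{prop}[Contraction]\label{prop:red}
There are constants $d,N_0,N_1$ with the following property. Let $\bar\bM\in\SSS(\ep)$, $L_0\le L\le\ell^2$ and $\rho=L^{-N_1}$. There is a holomorphic family of complex pairs $(g_a,f_a)\in C^4(\bar\Omega_L)\times C^2(\bar\Omega_L)$, defined for $a\in\mathbb C^d$ with $|a|<3\rho$ and real for real $a$, such that\textup{:}
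\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $[g_a-\bar g]_4+[f_a-\bar f]_2\le L^{-1}$.
\item If $\bM\in\SSS(\ep)$ is $L$-close to $\bar\bM$, there are $a=a(\bM)\in\R^d$ with $|a|\le\rho$ and an embedding $\Psi:\bar\Omega_{L/2}\to B(p,\ell^3)$ such that
\begin{align}\label{eq:approx}
[\Psi^*g-g_a]_4+[\Psi^*f-f_a]_2\le L^C(\ep+e^{-L/2}).
\end{align}
The image of $\Psi$ contains $\Omega_{L/4}$, and $[\d\Psi]_{11}+[\d\Psi^{-1}]_{11}\le L^C$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\DD,\Pi,\pi_j,e_j$ be given by Lemma \ref{lem:linear} for vector fields on $\bar\bM$, and let $\DD',\Pi',\pi'_j,e'_j$ be the corresponding objects for symmetric tensors. We choose $N_1$ in Steps 1 and 3, and then $N_0\gg N_1$ in Step 2. In these three steps $C$ does not depend on $N_0$ or $N_1$.

\textbf{Step 1: the family.} For $g=\bar g+h$ and a vector $c=(c_j)$, set
\[
V(h,c)=\bar\na\bar f-g^{ij}(\Gamma_{ij}-\bar\Gamma_{ij})+\sum_jc_je_j,\qquad \EE(h,c)=g-2\Ric(g)-\mathcal L_{V(h,c)}g .
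\]
These formulas make sense for complex $h$ and $c$. On a ball of fixed small radius, $\EE$ is a holomorphic map of $h\in C^{4,\alpha}$ and $c$, with values in $C^{2,\alpha}$, and it is bounded by $CL$. We have $\EE(0,0)=2\bar\Phi$. DeTurck's computation shows that the derivative in $h$ at $(0,0)$ is
\[
h\mapsto\Delta_{\mathrm{Lich}}h+h-\mathcal L_{\bar\na\bar f}h=\DD'h+\bar\Phi h+h\bar\Phi .
\]
For $a=(c,c')$, consider the problem
\begin{align}\label{eq:model}
\EE(h,c)-\Pi'h+\sum_jc_j'e_j'=0,\qquad h|_{\partial\bar\Omega_L}=0 .
\end{align}
By Lemma \ref{lem:linear}, its linearization has an inverse of norm at most $L^C$. If $N_1$ is large, the contraction principle gives a solution $h_a$ for $|a|<3\rho$. It is holomorphic in $a$, real for real $a$, and satisfies $\|h_a\|_{4,\alpha}\le L^C\rho$. Define
\[
g_a=\bar g+h_a,\qquad f_a=\scal(g_a)+g_a\big(V(h_a,c),V(h_a,c)\big).
\]
Since $[\bar\HH]_2\le\ep$, item (i) holds for large $N_1$.

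\textbf{Step 2: the gauge.} Let $\psi$ be as in Definition \ref{def:close}. If $X$ is a $C^1$-small vector field vanishing on $\partial\bar\Omega_L$, then $x\mapsto\exp_xX$ is a diffeomorphism of $\bar\Omega_L$. Let $(g_X,f_X)$ be the pullback of $(g,f)$ by $\psi\circ\exp X$, and put
\[
\mathcal G(X)=\na^{g_X}f_X-\bar\na\bar f+g_X^{ij}\big(\Gamma_{ij}(g_X)-\bar\Gamma_{ij}\big).
\]
Pointwise, $\mathcal G(X)$ is a $C^9$ function of $(x,X,\bar\na X,\bar\na^2X)$ with derivatives bounded by $L^C$. So $\mathcal G:C^{6,\alpha}\to C^{4,\alpha}$ has two derivatives bounded by $L^C$ on a ball of fixed small radius.

If $\psi^*(g,f)$ were equal to $(\bar g,\bar f)$, we would have $\mathcal G(0)=0$ and
\[
\mathcal G'(0)X=[X,\bar\na\bar f]+\bar\Delta X+\overline{\Ric}(X)=\DD X-\bar\Phi(X).
\]
In general, $\mathcal G(0)$ and $\mathcal G'(0)-\DD$ therefore have norm at most $L^{C-N_0}$. For large $N_0$, Lemma \ref{lem:linear} and the contraction principle give a solution of $\mathcal G(X)=\Pi X$ with zero boundary values and $\|X\|_{6,\alpha}\le L^{C-N_0}$.

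Set $\Psi=\psi\circ\exp X$, $h=\Psi^*g-\bar g$, $c_j=\pi_j(X)$, $c'_j=\pi'_j(h)$ and $a=(c,c')$. For $N_0\gg N_1$,
\[
\|h\|_{5,\alpha}+\|\Psi^*f-\bar f\|_{5,\alpha}+|a|\le\rho .
\]
The gauge equation says that $V(h,c)$ is the gradient of $\Psi^*f$ with respect to $\Psi^*g$. Hence
\begin{align}\label{eq:actual}
\EE(h,c)-\Pi'h+\sum_jc'_je'_j=2\Psi^*\Phi(g,f).
\end{align}

\textbf{Step 3: comparison.} Let $v=h-h_a$. Subtracting \eqref{eq:model} from \eqref{eq:actual} gives
\[
(\DD'-\Pi'+\mathcal P)v=2\Psi^*\Phi,
\]
where $\mathcal P$ is a linear differential operator of order two whose coefficients have $C^{2,\alpha}$ norm at most $L^C\rho$. For large $N_1$, the operator $\DD'-\Pi'+\mathcal P$ is invertible under Dirichlet conditions and satisfies \eqref{eq:linear} with $k=2$, for both values of $\beta$.

Let $\chi$ be a cutoff function that equals $1$ on $\bar\Omega_{L-1}$ and vanishes on $\partial\bar\Omega_L$. Since $\Pi'(\chi v)=\chi\Pi'v$, we get
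\[
(\DD'-\Pi'+\mathcal P)(\chi v)=2\chi\Psi^*\Phi+F,
\]
where $F$ is supported in $\{\bar b\ge L-1\}$ and $\|F\|_{2,\alpha}\le L^C$. We invert the first term using $\beta=0$ and the second using $\beta=1$. This yields $[v]_4\le L^C(\ep+e^{-L/2})$ on $\bar\Omega_{L/2}$. Since
\[
\Psi^*f=\scal(\Psi^*g)+|V(h,c)|^2_{\Psi^*g}-\Psi^*\HH,
\]
the estimate \eqref{eq:approx} follows.

\textbf{Step 4: the embedding.} In terms of $\Upsilon=\Psi^{-1}$, the gauge equation is the semilinear elliptic system
\[
\Delta_{g,\bar g}\Upsilon-\d\Upsilon(\na f)+\Big(\bar\na\bar f+\sum_jc_je_j\Big)\circ\Upsilon=0,
\]
where $\Delta_{g,\bar g}$ is the harmonic map Laplacian. As $\d\Upsilon$ is almost isometric, interior estimates give the stated bounds for $\d\Psi^{-1}$, and hence for $\d\Psi$.

Finally, $f(\Psi(\bar p))\le C$, so $d(p,\Psi(\bar p))\le C$ by Lemma \ref{lem:b}. Lifting paths shows that $\Psi(\bar\Omega_{L/2})$ contains $B(\Psi(\bar p),L/3)$, which contains $\Omega_{L/4}$.
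\end{proof}

\section{Covering estimates and the entropies of almost shrinkers}\label{sec:cover}

\subsection*{Extension}
We show that the radius of a comparison can be squared at a polynomial cost.

\begin{prop}[Extension]\label{prop:ext}
For each $C_1$ there is an exponent $N_2$ such that the following holds for $L_0\le L\le\ell$. Let $\bM,\bar\bM\in\SSS(\ep)$, and let $\psi:\bar\Omega_{L/4}\to B(p,\ell^3)$ be an embedding with
\[
[\d\psi]_{11}\le L^{C_1},\qquad [\psi^*g-\bar g]_2+|\psi^*f-\bar f|\le L^{-N_2}.
\]
Then $\bM$ is $L^2$-close to $\bar\bM$.
\end{prop}
\begin{proof}
Here $C$ may depend on $C_1$ but not on $N_2$. Put $r_j=(3/2)^jL/4$, and let $J\le C\log L$ be the first index with $r_J\ge L^2$. For $j\le J$, define the embeddings
\[
\psi_j=\varphi_j\circ\psi\circ\bar\varphi_{-j}:\bar\Omega_{r_j}\to M .
\]
They are well defined by Lemma \ref{lem:b}(iii). All trajectories involved stay in the balls of radius $\ell^3$, because on them $b\le e^{J/2}L\le CL^{5/2}$.

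The differential of the flow solves $\na_\sigma\,\d\varphi_\sigma=\na^2f\circ\d\varphi_\sigma$. Each higher covariant derivative solves a linear equation with the same bounded coefficient. Its source is a polynomial in lower derivatives, in $\na f$ and in bounded tensors. Gronwall's inequality and induction give
\begin{align}\label{eq:rough}
[\d\psi_j]_{11}\le L^C\qquad(j\le J).
\end{align}

For two weighted metrics on one domain, let $h,G,Q,q$ be the differences of their metrics, connections, $(3,1)$-curvature tensors and potentials. Put
\[
e=|h|^2+|G|^2+|Q|^2+q^2 .
\]
Let $I_j$ be the unweighted integral of $e$ over $\bar\Omega_{r_j}$, for the pairs $\psi_j^*(g,f)$ and $(\bar g,\bar f)$. Then $I_0\le L^{C-2N_2}$. By \eqref{eq:rough} and interpolation, there is $\vartheta=\vartheta(n)>0$ such that, whenever $I_j\le1$,
\begin{align}\label{eq:interp}
[\psi_j^*g-\bar g]_{10}+[\psi_j^*f-\bar f]_{10}\le L^CI_j^{\vartheta}\quad\text{on }\bar\Omega_{r_j}.
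\end{align}

We claim that, if $j<J$ and $|\psi_j^*g-\bar g|\le1/2$ on $\bar\Omega_{r_j}$, then
\begin{align}\label{eq:step}
I_{j+1}\le CI_j+L^C(\ep^2+e^{-L/100}).
\end{align}
For $\sigma\in[0,1]$, consider the pairs $(\varphi_\sigma\circ\psi_j)^*(g,f)$ and $\bar\varphi_\sigma^*(\bar g,\bar f)$ on $\bar\Omega_{r_j}$. Both metrics are uniformly equivalent to $\bar g$, and each has bounded curvature and curvature derivatives. Each pair solves
\[
\partial_\sigma g=g-2\Ric-2\Phi,\qquad \partial_\sigma f=f-\scal+\HH .
\]
In particular, $\partial_\sigma\Gamma=g^{-1}*\na\Ric+O(\ep)$ and $\partial_\sigma\Rm=\Delta\Rm+g^{-1}*\Rm*\Rm+O(\ep)$. We subtract the two sets of equations, as in \cite{Kot}. With bars now referring to the second evolving metric, this gives
\begin{gather*}
|\partial_\sigma h|+|\partial_\sigma q|\le C(e^{1/2}+\ep),\qquad |\partial_\sigma G|\le C(e^{1/2}+|\bar\na Q|+\ep),\\
|\partial_\sigma Q-\bar\Delta Q-\bar\na_iU^i|\le C(e^{1/2}+\ep),
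\end{gather*}
where $U^i=g^{ik}\na_k\Rm-\bar g^{ik}\bar\na_k\Rm$ satisfies $|U|\le C(|h|+|G|)$.

Take the time-independent weight $\xi=\chi^2\exp(-(\bar b-0.92r_j)_+)$, where $\chi$ equals $1$ on $\bar\Omega_{r_j-1}$ and vanishes on $\partial\bar\Omega_{r_j}$. Then $|\bar\na\xi|^2/\xi\le C\xi+Ce^{-L/100}$. We integrate by parts and absorb the terms containing $\bar\na Q$, obtaining
\[
\frac{\d}{\d\sigma}\int\xi e\le C\int\xi(e+\ep^2)+C\int\frac{|\bar\na\xi|^2}{\xi}|Q|^2\le C\int\xi e+L^C(\ep^2+e^{-L/100}).
\]
The last step uses $|Q|\le C$ and the polynomial volume bound. Since $\xi=1$ on $\bar\varphi_{-1}(\bar\Omega_{r_{j+1}})$, integration over $[0,1]$ proves \eqref{eq:step}.

Now $C^J$ is bounded by a power of $L$. If $N_2$ is large, \eqref{eq:interp} and \eqref{eq:step} show by induction that $I_j\le L^{C-2N_2}$ and $|\psi_j^*g-\bar g|\le1/2$ for all $j\le J$. After a further increase of $N_2$, the right side of \eqref{eq:interp} for $j=J$ is at most $L^{-2N_0}$.
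\end{proof}

\subsection*{The covering}

\begin{prop}\label{prop:cover}
For $L_0\le L\le\ell^2$, there is a subset of $\SSS(\ep)$ with at most $L^C$ elements such that every member of $\SSS(\ep)$ is $L$-close to one of them.
\end{prop}
\begin{proof}
Let $\mathcal N(L)$ be the least size of such a subset. On balls of fixed radius, the almost shrinkers are precompact in the pointed $C^{11}$ Cheeger--Gromov topology, uniformly for small $\ep$. Any two of them in a small neighborhood of a limit point are $L_0^2$-close to each other. Hence $\mathcal N(L)\le C$ for $L_0\le L\le L_0^2$.

We claim that $\mathcal N(L^2)\le L^C\mathcal N(L)$ for $L_0\le L\le\ell$. Consider the members that are $L$-close to a given $\bar\bM$. Sort them according to the position of $a(\bM)$ in a grid of mesh $L^{-N_3}$ in $\R^d$. This produces at most $CL^{dN_3}$ groups.

Let $\bM,\bM'$ belong to the same group, with embeddings $\Psi,\Psi'$. By Cauchy's estimate, $a\mapsto(g_a,f_a)$ is $L^C$-Lipschitz on $\{|a|\le\rho\}$. The map $\psi=\Psi\circ(\Psi')^{-1}$ is defined on $\Omega'_{L/4}$. It satisfies $[\d\psi]_{11}\le L^{C_1}$, with $C_1$ independent of $N_3$, and by \eqref{eq:approx},
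\[
[\psi^*g-g']_2+|\psi^*f-f'|\le L^C(L^{-N_3}+\ep+e^{-L/2}).
\]
For large $N_3$, Proposition \ref{prop:ext} shows that $\bM$ is $L^2$-close to $\bM'$. Choosing one member from each group proves the claim.

Iterating the claim gives $\mathcal N(L)\le C\,L^{C(1/2+1/4+\cdots)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Normalize the potentials by $\HH=0$, so that $0\le f(p)\le n/2$. By Shi's estimates and the noncollapsing theorem for shrinkers \cite{LW}, these shrinkers lie in $\SSS(\ep)$ for some $B=B(n,A,Y)$ and every small $\ep$. Apply Proposition \ref{prop:cover} with $L=C/\eta$. The point $\psi^{-1}(p)$ lies within a bounded distance of $\bar p$. Subdividing each class according to the position of this point, up to an error $L^{-1}$, multiplies the number of classes by at most $CL^n$. Each new class has diameter at most $\eta$.
\end{proof}

\subsection*{A quantitative Sard theorem}

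\begin{thm}\label{thm:sard}
For small $\ep$, the set $\{\VV(\bM):\bM\in\SSS(\ep)\}$ can be covered by $|\log\ep|^C$ intervals of length $\ep$.
\end{thm}
\begin{proof}
Take $L=\ell^2$, so that $e^{-L/2}\le\ep$. By Proposition \ref{prop:cover}, it suffices to consider the members that are $L$-close to a fixed $\bar\bM$. Let $\chi$ be a cutoff function supported in $\bar\Omega_{L/2}$ and equal to $1$ on $\bar\Omega_{L/2-1}$. Define
\[
F(a)=\int\chi\,\big(|\na f_a|_{g_a}^2+\scal(g_a)+f_a-n+1\big)\,\d V_{f_a},
\]
where all expressions are continued holomorphically from real $a$. By Proposition \ref{prop:red}(i), $F$ is holomorphic and bounded by $C$ on $\{|a|<3\rho\}$.

Let $a=a(\bM)$. By \eqref{eq:approx} and \eqref{eq:id1}, both $\Phi(g_a,f_a)$ and $w(g_a,f_a)$ are bounded by $L^C\ep$ on $\bar\Omega_{L/2}$. The $a$-derivatives of $(g_a,f_a)$ are bounded by $L^C$ in $C^2$. After an integration by parts, a term containing a derivative of $\chi$ contributes at most $L^Ce^{-L^2/20}$. Thus \eqref{eq:var} gives
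\begin{align}\label{eq:nearcrit}
|\na F(a)|\le L^C\ep .
\end{align}
In the same way, $F(a)=\int\chi\,(w(g_a,f_a)+1)\,\d V_{f_a}+O(\ep)$. The set $\Psi(\{\chi=1\})$ contains $\Omega_{L/4}$, and the rest of $B(p,\ell^3)$ has weighted volume at most $\ep$. Hence
\begin{align}\label{eq:value}
|F(a)-\VV(\bM)|\le L^C\ep .
\end{align}

Let $P$ be the Taylor polynomial of $F$ at $0$ of degree $D=\lceil3\ell\rceil$. Its coefficients are real. Cauchy's estimates give $|F-P|\le C(2/3)^D\le C\ep$ on $\{|a|\le2\rho\}$, and then $|\na F-\na P|\le L^C\ep$ on $\{|a|\le\rho\}$. So \eqref{eq:nearcrit} and \eqref{eq:value} also hold for $P$. By Lemma \ref{lem:yomdin}, the values $\VV(\bM)$ lie in $\ell^C$ intervals of length $\ell^C\ep$. Subdividing these intervals completes the proof.
\end{proof}

\section{Lojasiewicz inequality and length estimates at Type I singularities}\label{sec:loja}

We return to the Type I flow, and constants again depend on $n,A,Y$. In this section $\delta>0$ is small and $\lambda=|\log\delta|$.

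\subsection*{Almost self-similar times}

\begin{defn}
A time $s\ge\lambda^2$ is called \textbf{$\delta$-good} if $W(s+\lambda^2)-W(s-\lambda^2)\le\delta^2$.
\end{defn}

At a good time the flow is an almost shrinker. It is important that the error is linear in $\delta$, up to logarithms.

\begin{prop}\label{prop:good}
There are constants $\delta_0$, $B$ and $C_2$ such that the following holds for $\delta\le\delta_0$ and $\ep=\delta\lambda^{C_2}$. If $s$ is $\delta$-good, then $D_k(s)\le C_k\ep$ for every $k$. Moreover, there is a function $\hat f$ such that
\[
\bM=(M,g_s,\hat f,p)\in\SSS(\ep)\qquad\text{and}\qquad|\VV(\bM)-e^{W(s)}|\le\delta\lambda^C .
\]
\end{prop}
\begin{proof}
Put $W_0=W(s)$, and rescale parabolically so that $s$ corresponds to $t=-1$. We write $\tau=-t$ and $f=f_z$. At time $t$, the symbols $w$ and $|\Phi|$ refer to the pair $(\tau^{-1}g(t),f(t))$.

\textbf{Step 1.} We first show that
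\begin{align}\label{eq:wL1}
\int|w-W_0|\,\d\nu_t\le3\delta^2\qquad\text{for }-e^{\lambda^2}\le t\le-1 .
\end{align}
Let $\phi$ solve the heat equation starting at time $t$, with $|\phi|\le1$. Perelman's identity \cite[Section 9]{Per} gives
\[
\frac{\d}{\d t'}\int\phi\,(w-W_0)\,\d\nu_{t'}=\frac2{|t'|}\int\phi\,|\Phi|^2\,\d\nu_{t'} .
\]
So this integral changes by at most $\delta^2$ between $t$ and $t_1=-e^{-\lambda^2}$. By \eqref{eq:grad}, $|\na\phi|\le1$ at time $t_1$. Lemma \ref{lem:typeI}(iii) allows us to replace $\phi(\cdot,t_1)$ by the constant $\phi(p,t_1)$, with an error $C|t_1|^{1/2}\le\delta^2$. Finally, $|\int(w-W_0)\,\d\nu_{t_1}|\le\delta^2$. As $\phi(\cdot,t)$ is arbitrary, \eqref{eq:wL1} follows.

\textbf{Step 2.} Choose $t_0\in[-e\lambda^8,-\lambda^8]$ with $\int|\Phi|^2\d\nu_{t_0}\le\delta^2$. The function $F=\tau(f-W_0)$ satisfies $\square F=-n/2-(w-W_0)$. Let $\hat F$ solve
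\[
\square\hat F=-n/2,\qquad\hat F(t_0)=F(t_0),
\]
and set $\hat f=\hat F(-1)$ and $\psi=\hat f-(f(-1)-W_0)$. Since $\square|\hat F-F|\le|w-W_0|$ weakly, \eqref{eq:wL1} gives
\begin{align}\label{eq:psiL1}
\int|\psi|\,\d\nu_{-1}\le C\delta^2\lambda^8 .
\end{align}

The tensor $\mathcal T=g/2-\tau\Ric-\na^2\hat F$ solves the Lichnerowicz heat equation, so $\square|\mathcal T|\le C\tau^{-1}|\mathcal T|$ weakly. At time $t_0$ we have $|\mathcal T|=|\Phi|$. Therefore $|\mathcal T|(t)\le\lambda^C\,\mathsf P_{t_0,t}|\Phi|$ for $t\in[-2,-1]$.

Apply \eqref{eq:wang} with $x\in B_{g(-1)}(p,\lambda^4)$ and $y\in B_{g(t)}(p,1)$. The exponential factor is bounded. Averaging in $y$ against $\nu_t$, which gives this unit ball a definite mass, we obtain
\[
(\mathsf P_{t_0,t}|\Phi|)^2(x)\le C\int\mathsf P_{t_0,t}(|\Phi|^2)\,\d\nu_t=C\int|\Phi|^2\,\d\nu_{t_0}\le C\delta^2 .
\]
From now on we work at $t=-1$, where $\mathcal T=\Phi(g,\hat f)$. Interior parabolic estimates yield
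\begin{align}\label{eq:That}
[\Phi(g,\hat f)]_l\le C_l\,\delta\lambda^C\quad\text{on }B(p,\lambda^3),\ \text{for every }l .
\end{align}

\textbf{Step 3.} Fix $r\ge1$ with $r+2\le\lambda^3$. On $B(p,r+2)$, the density of $\nu_{-1}$ is bounded below, and $\na^2\psi$ is bounded together with all its derivatives. These bounds depend on $r$ but not on $\delta$. Interpolating between them and \eqref{eq:psiL1}, with exponent $1/2$, gives
\begin{align}\label{eq:psiCl}
[\psi]_l\le C_{l,r}\,\delta\lambda^4\quad\text{on }B(p,r).
\end{align}
Together with \eqref{eq:That} and Lemma \ref{lem:typeI}(ii), this proves the bound on $D_k(s)$ when $\lambda$ is large in terms of $k$. Otherwise the bound follows from $D_k\le C_k$.

By \eqref{eq:psiCl}, $|\hat f(p)|+|\na\hat f(p)|\le C$. Hence $|\na\hat f|\le C\lambda^3$ on $B(p,\lambda^3)$, and \eqref{eq:id1} shows that $[\na\HH(g,\hat f)]_1\le\delta\lambda^C$ there. By \eqref{eq:id2}, \eqref{eq:wL1} and \eqref{eq:psiCl}, the average of $|w(g,\hat f)|$ over $B(p,1)$ is at most $\delta\lambda^C$. By \eqref{eq:id1}, the same is true of $|\HH(g,\hat f)|$. Thus $[\HH(g,\hat f)]_2\le\delta\lambda^C$ on $B(p,\lambda^3)$. For suitable $B$ and $C_2$, we conclude that $\bM\in\SSS(\ep)$. Note that $\ell=|\log\ep|$ lies in $[\lambda/2,\lambda]$.

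\textbf{Step 4.} Write $\nu=\nu_{-1}$ and $\d\hat\nu=e^{-\psi}\d\nu=e^{-W_0}\d V_{\hat f}$. Let $\chi$ be a $1$-Lipschitz cutoff that vanishes outside $B(p,\ell^3)$ and equals $1$ on $B(p,\ell^3-1)$. By the Gaussian bounds, $\nu(\{\chi<1\})$ and $\hat\nu(B(p,\ell^3)\cap\{\chi<1\})$ are at most $\delta$. It therefore remains to show that
\begin{align}\label{eq:mass}
\Big|\int\chi^2(e^{-\psi}-1)\,\d\nu\Big|\le\delta\lambda^C .
\end{align}

Apply \eqref{eq:id2} to the potentials $f-W_0$ and $\hat f$, multiply by $\chi^2$, and integrate against $\nu$. Using \eqref{eq:wL1}, \eqref{eq:psiL1} and Step 3, we get
\[
\int\chi^2|\na\psi|^2\d\nu\le\delta\lambda^C+4\int\chi|\na\chi||\na\psi|\,\d\nu .
\]
Hence $\int\chi^2|\na\psi|^2\d\nu\le\delta\lambda^C$. It follows that $\phi=\chi(1-e^{\psi/2})$ satisfies $\int|\na\phi|^2\d\hat\nu\le\delta\lambda^C$. Integration by parts gives
\[
\int\phi^2\big(|\na\hat f|^2-\Delta\hat f\big)\d\hat\nu=2\int\phi\,\langle\na\phi,\na\hat f\rangle\,\d\hat\nu\le\frac12\int\phi^2|\na\hat f|^2\d\hat\nu+2\int|\na\phi|^2\d\hat\nu .
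\]
By Lemma \ref{lem:b}, $\frac12|\na\hat f|^2-\Delta\hat f$ is bounded below on $B(p,\ell^3)$, and it is at least $1$ outside a ball $B(p,C)$. On that smaller ball we use \eqref{eq:psiCl}. We obtain $\int\phi^2\d\hat\nu\le\delta\lambda^C$.

Finally, considering the cases $\psi\ge-1$ and $\psi<-1$ separately, we have
\[
-|\psi|\le e^{-\psi}-1\le2|\psi|+7(1-e^{\psi/2})^2e^{-\psi}.
\]
Together with \eqref{eq:psiL1}, this proves \eqref{eq:mass}.
\end{proof}

Since $W\ge-Y$, Theorem \ref{thm:sard} and Proposition \ref{prop:good} have the following consequence.

\begin{cor}\label{cor:values}
For $\delta\le\delta_0$, there is a union $\mathcal C_\delta$ of at most $|\log\delta|^C$ intervals of length $\delta$ such that $W(s)\in\mathcal C_\delta$ at every $\delta$-good time $s$.
\end{cor}

\begin{prop}\label{prop:bad}
For $\delta\le\delta_0$, the times $s\ge0$ that are not $\delta$-good form a set of measure at most $\delta^{-1}\lambda^C$.
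\end{prop}
\begin{proof}
For $j\ge1$, consider the intervals
\[
J_j=\big[W((j-1)\lambda^2),\,W((j+2)\lambda^2)\big]\subset[-Y,0].
\]
Since $W$ is nondecreasing, their interiors overlap at most three times.

Let $\delta\le\eta\le\delta_0$. If $|J_j|\le\eta^2$, then every $s\in[j\lambda^2,(j+1)\lambda^2]$ is $\eta$-good, because $|\log\eta|\le\lambda$. In that case $J_j$ lies in the $\eta^2$-neighborhood of $\mathcal C_\eta$, which has measure at most $3\eta\lambda^C$. Consequently,
\[
\#\{j:\ \eta^2/4<|J_j|\le\eta^2\}\le36\,\eta^{-1}\lambda^C .
\]
We sum this over the values $\eta=2^i\delta\le\delta_0$ with $i\ge1$. In addition, at most $12Y\delta_0^{-2}$ indices satisfy $|J_j|>\delta_0^2/4$. So at most $\delta^{-1}\lambda^C$ indices satisfy $|J_j|>\delta^2$. A time that is not $\delta$-good lies in $[0,\lambda^2]$, or in $[j\lambda^2,(j+1)\lambda^2]$ for one of these indices.
\end{proof}

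\subsection*{Proofs of the main results}
Write $\mathfrak v=E^{1/2}+D_k$, and recall that $\mathfrak v\le C_k$.

\begin{proof}[Proof of Theorem \ref{thm:count}]
We may assume that $\delta$ is small in terms of $k$. Put $\delta'=\delta|\log\delta|^{-C_2-1}$. At a $\delta'$-good time, $E^{1/2}\le\delta'$, and Proposition \ref{prop:good} gives
\[
\mathfrak v\le C_k\delta'|\log\delta'|^{C_2}\le\delta .
\]
The first assertion now follows from Proposition \ref{prop:bad}, applied with $\delta'$.

For the second, let $C$ be the exponent in the first assertion and take $\delta=(2S)^{-1}(\log S)^{C+1}$. For large $S$, the set of $s\in[S,2S]$ with $\mathfrak v(s)>s^{-1}(\log s)^{C+1}$ has measure at most $C_kS/\log S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
By Theorem \ref{thm:count},
\[
\int_I\mathfrak v\,\d s\le\frac{|I|}S+\int_{1/S}^{C_k}|\{\mathfrak v>\delta\}|\,\d\delta\le C_k+C_k\int_{1/S}^{1/3}\frac{|\log\delta|^C}{\delta}\,\d\delta\le C_k(\log S)^{C+1}.\qedhere
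\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:partition}]
Let $\eta=\eta(n,k)>0$ be small. By Theorem \ref{thm:length}, we can divide $[0,S]$ into at most $C_k(\log S)^C$ intervals on each of which $\int D_{k+1}\,\d s\le\eta$. Since $|\partial_sf^z|\le\sqrt n\,|\Phi|$, a point with $f^z(s_i)\le k$ satisfies $f^z(s)<k+1$ for all $s\in[s_i,s_{i+1}]$. At such a point we integrate \eqref{eq:MRF} and its first $k$ covariant derivatives. Gronwall's inequality bounds the total change, measured with respect to $g^z(s_i)$, by $C(n,k)\eta\le1/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loja}]
Theorem \ref{thm:count} and the bound $E\le C$ imply that, for every $\kappa>1/2$,
\begin{align}\label{eq:weak}
|\{s\ge0:E(s)>y\}|\le C_\kappa\,y^{-\kappa}\qquad\text{for all }y>0 .
\end{align}
Let $s=-\log\tau$ and $E_*=\sup_{s'\ge s}E(s')$. By Fubini's theorem and \eqref{eq:weak} with $\kappa=1-\gamma$,
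\[
(\log2)\big(\Theta_z-W(s)\big)\le\int_s^\infty E\,\d s'\le\int_0^{E_*}|\{E>y\}|\,\d y\le C_\gamma E_*^{\gamma}.
\]
This is \eqref{eq:loja}.

Next, \eqref{eq:weak} with $\kappa\in(1/2,\zeta)$ gives $\int_0^\infty E^\zeta\,\d s\le C_\zeta$. For $s\in[j\log2,(j+1)\log2]$ we have $\WW_z(2^{-j-1})-\WW_z(2^{-j})\le E(s)$, and the summability statement follows.
\end{proof}

\end{document}
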